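# The hydrodynamic limit of Kawasaki dynamics for the Ising model at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the diffusive hydrodynamic limit for Kawasaki dynamics of the ferromagnetic Ising model in every dimension and at every temperature. The initial profile is arbitrary and may take values in the phase coexistence interval. The couplings may be random, with any bounded stationary ergodic law. The limit is a nonlinear diffusion equation with the Green–Kubo conductivity. Below the critical temperature it is a two-phase Stefan problem. The proof uses no spectral gap estimate for Kawasaki dynamics. It needs only uniqueness of the Gibbs measure and a weak Poincaré inequality for spin flips, at almost every chemical potential.

## 1. Introduction

### 1.1 Previous results

Kawasaki dynamics is the basic model of diffusion in an interacting lattice gas. Its density is expected to follow a diffusion equation whose coefficient vanishes on the coexistence interval [S]. The model is not of gradient type, and rigorous results rest on the method of Varadhan [V] and Quastel [Q1]. The best previous results we know are the following.

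- Varadhan and Yau [VY] proved the limit for translation-invariant interactions under a strong mixing condition that is uniform in the chemical potential; see also [BFG]. This condition excludes a phase transition.
- Faggionato and Martinelli [FM] treated i.i.d. site disorder in $d\ge3$, with no interaction except exclusion. They pointed to the dilute Ising lattice gas in the Griffiths regime as a case where their uniform spectral gap is unavailable. Quastel [Q2] treated site disorder in all dimensions, under a mixing condition on the disorder.
- Rezakhanlou [R] allowed phase transitions, for a continuous-spin model of gradient type. Spohn and Yau [SY] proved that the Green–Kubo conductivity of the lattice gas stays positive near criticality.
- The recent quantitative theory [FGW] and the structure theory of closed $L^2$ forms [BS] concern product measures.

The non-gradient method uses a spectral gap of order $\ell^{-2}$ in boxes of side $\ell$, uniformly in the density. At coexistence this estimate is false: the gap can be exponentially small [CCM].

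### 1.2 Setting

Let $d\ge1$, let $|x|$ be the sup norm, and let $\Lambda_r=\{x\in\mathbb Z^d:|x|\le r\}$. The disorder $\omega$ has a shift-invariant ergodic law $\mathbb P$ on $\Omega_0^{\mathbb Z^d}$, where $\Omega_0$ is a compact metric space, possibly a single point. Put $X=\Omega_0^{\mathbb Z^d}\times\{0,1\}^{\mathbb Z^d}$, with points $(\omega,\eta)$ and shifts $\tau_x$. A function on $X$ is *local* if it is continuous and depends on finitely many sites. We write
$$\Gamma_g=\sum_x\tau_xg,\qquad n_A=\sum_{x\in A}\eta_x,\qquad \mathcal F_A=\sigma(\omega,\eta_A).$$
The configuration $\eta^x$ is $\eta$ flipped at $x$, and $\eta^{xy}$ is $\eta$ with the values at $x,y$ exchanged. The corresponding increments are $\nabla_x$ and $\nabla_{xy}$. The letter $b$ denotes a nearest-neighbour bond.

The Hamiltonian, which includes the inverse temperature, is $H=\Gamma_W$. Here $W$ is local and supported in a set of diameter at most $R\ge1$. Let $H_\Lambda$ be the sum of the terms whose support meets $\Lambda$. The rates are $c_{x,x+e_i}=\tau_xc_i$, where the $c_i$ are strictly positive local functions satisfying detailed balance:
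$$c_b(\eta)=c_b(\eta^b)e^{-\nabla_bH(\eta)}.$$
Metropolis and heat-bath rates are examples.

On the torus $\mathbb T_N^d$, with a fixed environment $\omega^N$, we run the chain with generator $\mathcal L_N=N^2\sum_bc_b\nabla_b$. Torus configurations are extended periodically when needed. Call $(\omega^N)$ *typical* if
$$\operatorname{Av}_x\varphi(x/N)\,g(\tau_x\omega^N)\to\int\varphi\,d\theta\int g\,d\mathbb P$$
for all continuous $\varphi$ and $g$. By the ergodic theorem, the restrictions of $\mathbb P$-almost every $\omega$ to $[0,N)^d$ are typical. They remain so if $o(N^d)$ coordinates are changed.

Let $\mathcal M$ be the set of measurable maps $\mathbb T^d\to[0,1]$. With the weak topology it is compact and metrizable. The empirical density is $\rho^N_t(\theta)=\eta_{\lfloor N\theta\rfloor}(t)$.

**Thermodynamics.** We parametrize the chemical potential by $u=e^\lambda/(1+e^\lambda)$. Let $\mathscr G(u)$ be the set of shift-invariant probability measures on $X$, with $\omega$-marginal $\mathbb P$, under which the law of $\eta_\Lambda$ given $\mathcal F_{\Lambda^c}$ is $Z_\Lambda(\lambda)^{-1}e^{-H_\Lambda+\lambda n_\Lambda}$ for every finite $\Lambda$. For $u=0$ and $u=1$ this means $\eta\equiv0$ and $\eta\equiv1$.

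It is standard that $|\Lambda_r|^{-1}\log Z_{\Lambda_r}(\lambda)$ converges to a deterministic convex function $p(\lambda)$. The convergence holds for almost every $\omega$, for all $\lambda$, and uniformly in the boundary condition. The subgradients of $p$ fill $(0,1)$. Conditioning on the spins outside a sparse sublattice gives $\operatorname{Var}n_\Lambda\ge c(\lambda)|\Lambda|$, so $p$ is strictly convex. Hence the free energy $\psi(\rho)=\sup_\lambda(\lambda\rho-p(\lambda))$ is continuous on $[0,1]$ and $C^1$ on $(0,1)$, and
$$\Phi=\frac{e^{\psi'}}{1+e^{\psi'}}$$
extends to a continuous nondecreasing map of $[0,1]$ onto itself. The intervals on which $\Phi$ is constant are the coexistence intervals.

### 1.3 Results

Say that $\nu\in\mathscr G(u)$ satisfies **(P)** if there are $C<\infty$ and $\varepsilon_\ell\to0$ such that, for all bounded measurable $g$,
$$\nu\big[\operatorname{Var}(g\mid\mathcal F_{\Lambda_\ell^c})\big]\le C\sum_{x\in\Lambda_{2\ell}}\nu[(\nabla_xg)^2]+\varepsilon_\ell\|g\|_\infty^2 .\tag{P}$$

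**Hypothesis (H).** There is a Borel set $\mathcal U\subset(0,1)$ of full Lebesgue measure such that, for $u\in\mathcal U$, the set $\mathscr G(u)$ has a single element $\nu_u$, and $\nu_u$ satisfies (P).

No uniformity in $u$ is assumed. The measure $\nu_u$ is ergodic, since conditioning on an invariant event preserves $\mathscr G(u)$. For $u\in\mathcal U$ define symmetric matrices $\sigma(u)$ and $a(u)$ by
$$q\cdot\sigma(u)q=\inf_{g\text{ local}}\frac12\sum_{i=1}^d\nu_u\Big[c_i\big(q_i(\eta_0-\eta_{e_i})+\nabla_{0e_i}\Gamma_g\big)^2\Big],\qquad a(u)=\frac{\sigma(u)}{u(1-u)}.$$
They are Borel in $u$, because uniqueness makes $u\mapsto\nu_u$ weakly continuous on $\mathcal U$. Put $a=\mathrm{Id}$ outside $\mathcal U$. The hydrodynamic equation is
$$\partial_t\rho=\operatorname{div}\big(a(u)\nabla u\big),\qquad u=\Phi(\rho),\tag{1.1}$$
that is, $\partial_t\rho=\operatorname{div}(\sigma\nabla\psi'(\rho))$. A *weak solution* is a path $\rho\in C([0,T],\mathcal M)$ with $u\in L^2(0,T;H^1(\mathbb T^d))$ that satisfies (1.1) in distributions.

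**Theorem 1.** *Assume (H). Then $c\,\mathrm{Id}\le a\le C\,\mathrm{Id}$ for some constants $c,C>0$, and (1.1) has exactly one weak solution $\rho$ for each initial value $\rho_0\in\mathcal M$. Suppose that $(\omega^N)$ is typical and that $\rho_0^N\to\rho_0$ in probability. Then, for every continuous $\varphi$,*
$$\sup_{t\le T}\Big|\int(\rho^N_t-\rho_t)\varphi\,d\theta\Big|\longrightarrow0\quad\text{in probability.}$$

**Theorem 2.** *Let $s_x=2\eta_x-1$ and*
$$H=-\sum_{\{x,y\}}J_{xy}s_xs_y-\sum_xh_xs_x,$$
*where $(J,h)$ is bounded, stationary and ergodic, and $J\ge0$ has finite range. Then (H) holds in each of the following cases.*

*(a) $h\equiv0$, with no restriction on the size of $J$.*

*(b) $h$ is arbitrary, and $J$ is nearest-neighbour with $J_{xy}\le\beta$ for some $\beta<\beta_c(d)$.*

Case (a) is the main result. Consider the ordinary Ising model with lattice-symmetric rates. Then $a$ is scalar, and (1.1) reads $\partial_t\rho=\Delta A(\rho)$ with $A(\rho)=\int_0^{\Phi(\rho)}a$. For $\beta>\beta_c$ the function $A$ is constant exactly on $[\frac{1-m_*}2,\frac{1+m_*}2]$, where $m_*$ is the spontaneous magnetization. This is the two-phase Stefan problem. Case (a) also covers the critical temperature, and the dilute Ising lattice gas at all temperatures and dilutions.

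Case (b) with $J=0$ gives the hydrodynamic limits of [FM, Q2] for every bounded ergodic field. Rates that depend only measurably on the field are covered by including the values of $c_be^{\nabla_bH/2}$ in $\omega$. We do not verify (H) for random fields at low temperature, and we obtain no rate of convergence.

### 1.4 Method

The proof has three new ingredients.

1. **An exact gradient identity (Section 2).** We construct a bounded observable whose mean is $u$ under every measure in $\mathscr G(u)$, and whose spatial gradient is exactly a sum of long-jump currents. It replaces the multiscale estimates on disorder fluctuations in [FM, Q2].
2. **Closed forms without a conservative gap (Section 3).** Varadhan's decomposition follows from (P) at a single chemical potential. The potential of a closed form need only concentrate in probability. It is then localized along a randomly growing set.
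3. **Exceptional chemical potentials carry no current (Section 5).** The values $u\in\mathcal U$ already account for the whole loss of free energy. Thus no analysis of the coexisting or critical states is needed.

Section 4 proves uniqueness for (1.1), and Section 6 proves Theorem 2. Constants $c,C$ may change from line to line.

## 2. Long exchanges and a gradient identity

Call a measure $m$, on $X$ or on torus configurations, *reversible* if $m[g(\eta^b)]=m[ge^{-\nabla_bH}]$ for all $b$ and $g$. By composition, the analogous formula holds for every finite permutation of sites. In particular, any single exchange changes $m$ by a bounded density.

Let $D_xH$ be the value of $H$ at $\eta_x=1$ minus its value at $\eta_x=0$. Put
$$\alpha_x=\kappa\,e^{\eta_xD_xH},$$
with $\kappa$ chosen so that $c\le\alpha_x\le\frac12$. If the points of a finite set $A$ are at mutual distances greater than $R$, then $H-\sum_{x\in A}\eta_xD_xH$ does not depend on $\eta_A$. Therefore, for reversible $m$,
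$$\Big(\prod_{x\in A}\alpha_x\Big)m\quad\text{is invariant under permutations of the spins in }A.\tag{2.1}$$
Similarly, the Gibbs property with parameter $u\in[0,1]$ is equivalent to
$$\nu[\alpha_x(\eta_x-u)g]=0\quad\text{for all $x$ and all bounded $g$ not depending on }\eta_x.\tag{2.2}$$

**Lemma 2.1.** *Let $\pi$ be a self-avoiding lattice path of length $n$ from $x$ to $y$. One can pass from any $\eta$ to $\eta^{xy}$ by exchanges along $\pi$, using each bond at most once, so that the configuration $\eta[b]$ just before $b$ is used satisfies*
$$m\big[g(\eta[b]);\ b\text{ is used}\big]\le Cn^4m[g]$$
*for all $g\ge0$ and all reversible $m$.*

*Proof.* We may assume $\eta_x=1$ and $\eta_y=0$. Let $x=p_1,\dots,p_k$ be the occupied sites of $\pi$ in order, and put $p_{k+1}=y$. Move the particle at $p_k$ to $p_{k+1}$, then the one at $p_{k-1}$ to $p_k$, and so on. Each intermediate configuration arises from $\eta$ by two exchanges, $(p_{j+1},y)$ and $(p_j,w)$, with $w\in\pi$. There are at most $(n+1)^4$ such pairs of exchanges, and each changes $m$ by a bounded density. ∎

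Fix a direction $i$ and put $v=(R+1)e_i$. Define
$$Y=\sum_{n\ge0}\eta_{nv}\,\alpha_{nv}\prod_{0\le k<n}(1-\alpha_{kv}),\qquad \gamma_n=\alpha_0\alpha_{nv}\prod_{0<k<n}(1-\alpha_{kv}).$$
If each site $nv$ is accepted with probability $\alpha_{nv}$, then $Y$ is the mean occupation of the first accepted site. It is continuous, takes values in $[0,1]$, and satisfies $Y=\alpha_0\eta_0+(1-\alpha_0)\tau_vY$. Since the weights in $Y$ sum to one,
$$Y-\tau_vY=\sum_{n\ge1}\gamma_n(\eta_0-\eta_{nv}),\tag{2.3}$$
$$Y-u=\sum_{n\ge0}\alpha_{nv}(\eta_{nv}-u)\prod_{0\le k<n}(1-\alpha_{kv}).\tag{2.4}$$
We have $\gamma_n\le Ce^{-cn}$. By (2.1), $\gamma_nm$ is invariant under the exchange $(0,nv)$ for every reversible $m$. By (2.2), under a Gibbs measure the $n$th term of (2.4) is orthogonal to every function not depending on $\eta_{nv}$.

**Forms.** Let $\nu$ be a reversible shift-invariant probability measure on $X$. A *form* is an element $\xi\in L^2(\nu)^d$, extended to all bonds by $\xi_{x,x+e_i}=\tau_x\xi_i$. We use the inner product
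$$\langle\xi,\xi'\rangle=\tfrac12\sum_i\nu[c_i\xi_i\xi_i'].$$
A form is *closed* if its sum along any finite sequence of bond exchanges vanishes almost surely on the event that the sequence returns to its initial configuration. Equivalently, in each box there is a measurable *potential* $F$ with $\nabla_bF=\xi_b$ for all bonds in the box. Then $\xi_{xy}:=\nabla_{xy}F$ does not depend on the choice of $F$. Writing $\|\cdot\|$ for the $L^2(\nu)$ norm, Lemma 2.1 gives
$$\|\xi_{xy}\|\le C|x-y|^5\langle\xi,\xi\rangle^{1/2}.\tag{2.5}$$

The *linear* forms $\hat q=(q_i(\eta_0-\eta_{e_i}))_i$, for $q\in\mathbb R^d$, are closed. So are the *exact* forms $\nabla\Gamma_g=(\nabla_{0e_i}\Gamma_g)_i$, for local $g$. Let $\mathcal E$ be the closure of the exact forms. Define the *slope* of a closed form by
$$\operatorname{sl}_i(\xi)=\frac1{2(R+1)}\sum_{n\ge1}\nu[\gamma_n(\eta_0-\eta_{nv})\xi_{0,nv}].$$
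By (2.5) this functional is bounded, uniformly in $\nu$.

**Lemma 2.2.** *If $\nu\in\mathscr G(u)$ and $\xi\in\hat q+\mathcal E$, then $\operatorname{sl}(\xi)=u(1-u)q$. Moreover $c\,\mathrm{Id}\le a\le C\,\mathrm{Id}$.*

*Proof.* For local $g$ put $C_g(x)=\nu[(Y-u)\tau_xg]$. By (2.4) and the orthogonality just noted, $\sum_x|C_g(x)|<\infty$. The exchange symmetry of $\gamma_n\nu$ and (2.3) give
$$(R+1)\operatorname{sl}_i(\nabla\Gamma_g)=-\sum_x\big(C_g(x)-C_g(x-v)\big)=0.$$

Next, (2.2) gives $\nu[\gamma_n(\eta_0-\eta_{nv})^2]=2u(1-u)\nu[\gamma_n]$. By shift invariance,
$$\sum_nn\,\nu[\gamma_n]=\sum_{k\le0<l}\nu\Big[\alpha_{kv}\alpha_{lv}\prod_{k<j<l}(1-\alpha_{jv})\Big]=1.$$
Since $\hat q_{0x}=(q\cdot x)(\eta_0-\eta_x)$, we obtain $\operatorname{sl}(\hat q)=u(1-u)q$.

Cauchy–Schwarz and (2.5) give $|\operatorname{sl}(\xi)|^2\le Cu(1-u)\langle\xi,\xi\rangle$, which is the lower bound on $a$. The upper bound follows by taking $g=0$ in the definition of $\sigma$. ∎

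## 3. Closed forms

**Theorem 3.** *Let $0<u<1$, and let $\nu\in\mathscr G(u)$ be ergodic and satisfy (P). Then every closed form belongs to $\hat q+\mathcal E$ for some $q\in\mathbb R^d$.*

In this section constants may depend on $\nu$.

### 3.1 Sublinearity

**Lemma 3.1.** *For every closed form $\xi$ there is $q\in\mathbb R^d$ with $\|\xi_{0x}-\hat q_{0x}\|=o(|x|)$.*

*Proof.* We first prove the estimate in $L^1$. For empty sites $y\ne y'$ of $\eta$ put $\Delta(y,y')=\xi_{yy'}(\eta^y)$, and put $\Delta(y,y)=0$. In terms of a potential, $\Delta(y,y')=F(\eta^{y'})-F(\eta^y)$, so $\Delta$ is additive. Let $y(x)$ be the first empty site among $x,x+e_1,\dots$, and set $\chi(x)=\Delta(y(0),y(x))$. Then
$$\chi(x+x')=\chi(x)+\tau_x\chi(x').$$
The variable $|y(0)|$ has an exponential tail, and flips change $\nu$ by a bounded density. So (2.5) and Cauchy–Schwarz give $\chi(x)\in L^1$.

By the ergodic theorem, $\chi(ne_i)/n$ converges in $L^1$. The difference
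$$\tau_{e_j}\chi(ne_i)-\chi(ne_i)=\tau_{ne_i}\chi(e_j)-\chi(e_j)$$
is bounded in $L^1$. The limit is therefore invariant under all shifts, hence a constant $q_i$. Adding over coordinates gives $\nu|\chi(x)-q\cdot x|=o(|x|)$. On $\{\eta_0=\eta_x=0\}$ we have $\chi(x)=\xi_{0x}(\eta^0)=-\xi_{0x}(\eta^x)$. Consequently $\nu|\xi_{0x}-\hat q_{0x}|=o(|x|)$.

It remains to show that the variables $(\xi_{0x}/|x|)^2$ are uniformly integrable. This refines the moving particle lemma of [SY, Q2]. For large $|x|$, take a shortest lattice path $\pi$ from $0$ to $x$. Choose points $0=x_0,\dots,x_n=x$ along it, with successive path distances between $dR+1$ and $2(dR+1)$. Given $(\omega,\eta)$, mark both endpoints, and mark each other $x_k$ independently with probability $\alpha_{x_k}$.

By (2.1), the joint law of the marks and of $(\omega,\eta)$, weighted by $\alpha_0\alpha_x$, is invariant under permutations of the marked spins. Such a permutation therefore changes the unweighted law by a density bounded independently of $x$.

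Write the exchange $(0,x)$ as a product of exchanges of consecutive marked sites, first forward and then backward. Realize each of these along $\pi$ by Lemma 2.1. This takes at most $2|\pi|$ steps. Given $(\omega,\eta)$, the points $x_k,x_l$ are consecutive marks with probability at most $Ce^{-c(l-k)}$. Hence, for each bond $b\in\pi$ and each $g\ge0$,
$$E\sum_{\text{uses of }b}g(\text{current configuration})\le C\sum_{r\ge1}r\cdot r^4e^{-cr}\,\nu[g]\le C\nu[g].$$
For any $K>0$,
$$|\xi_{0x}|\le2|\pi|K+\sum_{\text{steps}}(|\xi_b|-K)_+ .$$
By Cauchy–Schwarz and the preceding bound, the last sum has $L^2$ norm at most $C|x|\max_i\|(|\xi_i|-K)_+\|$. This proves uniform integrability. ∎

### 3.2 From flips to exchanges

We use the following inequality, valid for any real variable $Z$ and any $\sigma$-field $\mathcal A$:
$$P\big(|Z-\operatorname{med}(Z\mid\mathcal A)|>2/t_0\big)\le4\sup_{|t|\le t_0}E\operatorname{Var}(e^{itZ}\mid\mathcal A).\tag{3.1}$$
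Indeed, if $Z'$ is a conditionally independent copy, then $Z-Z'$ has characteristic function $1-E\operatorname{Var}(e^{itZ}\mid\mathcal A)$. The symmetrization inequality and Lévy's truncation inequality give (3.1).

Put $\mathcal C_\ell=\mathcal F_{\Lambda_\ell^c}\vee\sigma(n_{\Lambda_\ell})$.

**Lemma 3.2.** *Suppose that $|g_\ell|\le1$ and*
$$\delta_\ell:=\ell^{-d}\sum_{x,y\in\Lambda_{4\ell}}\|\nabla_{xy}g_\ell\|^2\to0.$$
*Then $\nu[\operatorname{Var}(g_\ell\mid\mathcal C_\ell)]\to0$.*

*Proof.* We may take $g=g_\ell$ real and $\ell$ large. Put $L=\ell^{d/2}$. The idea is to compensate each flip in $\Lambda_{2\ell}$ by an opposite flip in a distant reservoir.

*The reservoir.* Let $V=(V_y)$ be i.i.d. uniform variables on $[0,1]$, independent of $(\omega,\eta)$. Put
$$M=\{y\in(R+1)\mathbb Z^d\cap(\Lambda_{4\ell}\setminus\Lambda_{3\ell}):V_y\le\alpha_y\}.$$
For small $c$, the event $A=\{|M|\ge c\ell^d\}$ has probability tending to one. Given $\mathcal R=\sigma(\omega,M,\eta_{M^c})$, the spins in $M$ are i.i.d. Bernoulli$(u)$, because the factors $\alpha_y$ cancel their interaction energy.

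Let $\bar g(s)$ be the average of $g$ over all arrangements of $s$ particles in $M$. It is $\mathcal R$-measurable. The Bernoulli–Laplace inequality [DS] states that, for the uniform measure on these arrangements, $\operatorname{Var}g\le C|M|^{-1}\sum_{x,y\in M}E(\nabla_{xy}g)^2$. Therefore
$$E|g-\bar g(n_M)|^2\to0.\tag{3.2}$$

Let $Z$ be $n_{\Lambda_{2\ell}}$ minus its smallest conditional median given $\mathcal F_{\Lambda_{2\ell}^c}$. This median depends only on $\omega$ and on the spins in $\Lambda_{2\ell+R}\setminus\Lambda_{2\ell}$. Apply (P) at scale $2\ell$ to $\exp(itn_{\Lambda_{2\ell}}/L)$. Together with (3.1), this shows that $Z/L$ is tight. Hence $I/L$ is tight too, where
$$I=n_M-\lfloor u|M|\rfloor+Z.$$

*Compensated functions.* Fix $K\ge1$ and let $\phi(t)=\min(1,(2-|t|)_+)$. For integers $|j|\le KL$ define
$$s_j=j+\lfloor u|M|\rfloor-Z,\qquad k_j=1_A\,\phi\Big(\frac Z{KL}\Big)\bar g(s_j).$$
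On $A\cap\{|Z|\le2KL+1\}$, both $s_j$ and $|M|-s_j$ are at least $c\ell^d$, and Stirling's formula gives $P(n_M=s_j\mid\mathcal R)\ge c_K/L$. On all of $A$ this probability is at most $C/L$, with $C$ independent of $K$.

Flip a spin at $x\in\Lambda_{2\ell}$, keeping $V$ fixed. The set $M$ is unchanged, and $s_j$ moves by one in the opposite direction. Removing a uniform element from a uniform subset gives a uniform subset, and the same is true of adding one. So the change in $\bar g(s_j)$ is
$$E\Big[\operatorname{Av}_{y\in M:\,\eta_y\ne\eta_x}\nabla_{xy}g\ \Big|\ \mathcal R,\ n_M=s_j\Big].$$
The cutoff $\phi$ changes by at most $1/(KL)$. Use Jensen's inequality and the lower bound $c_K/L$, and then sum over $j$ and $x$. This gives
$$\frac1L\sum_{|j|\le KL}\sum_{x\in\Lambda_{2\ell}}E(\nabla_xk_j)^2\le C_K\delta_\ell+\frac CK .$$

For fixed $V$ let $\hat k_j=\nu[k_j\mid\mathcal F_{\Lambda_\ell^c}]$. It is obtained by integrating $\eta_{\Lambda_\ell}$ against the Gibbs kernel, so it is also $\mathcal R$-measurable. Since $\{I=j\}=\{n_M=s_j\}$, the upper bound $C/L$ and (P) yield
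$$E\big[|k_I-\hat k_I|^2;\ A,\ |I|\le KL\big]\le\frac CL\sum_jE|k_j-\hat k_j|^2\le C_K\delta_\ell+\frac CK+CK\varepsilon_\ell .$$

On $A\cap\{|I|\le KL,\ |Z|\le KL\}$ we have $k_I=\bar g(n_M)$. Also, $\hat k_I1_{|I|\le KL}$ is measurable with respect to $\mathcal C_\ell\vee\sigma(V)$. Let $\ell\to\infty$ and then $K\to\infty$, and use (3.2). We obtain $E\operatorname{Var}(g\mid\mathcal C_\ell\vee\sigma(V))\to0$. Since $V$ is independent of $(\omega,\eta)$, the lemma follows. ∎

### 3.3 Localization along a random set

As in [V, VY], we control boundary terms by martingale increments. Revealing the boundary blocks in random order makes this possible without any mixing assumption.

**Lemma 3.3.** *Let $\xi$ be a form. Suppose that bounded measurable functions $F_\ell$ satisfy*
$$\|F_\ell\|=o(\ell^{1+d/2}),\qquad \epsilon_\ell':=\max_{b\subset\Lambda_\ell}\|\nabla_bF_\ell-\xi_b\|\to0 .$$
*Then $\xi\in\mathcal E$.*

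*Proof.* Let $B_b$ be the set of sites within distance $R$ of $b$, and let $G_A=\nu[F_\ell\mid\mathcal F_A]$. If $B_b\subset A$, then $\nabla_bH$ is $\mathcal F_A$-measurable, and reversibility gives
$$\nabla_bG_A=\nu[\nabla_bF_\ell\mid\mathcal F_A].\tag{3.3}$$
Let $\partial A$ be the set of bonds $b$ that meet $A$ and satisfy $B_b\not\subset A$.

Consider the following Markov chain on sets, independent of $(\omega,\eta)$. It starts from $\Lambda_{\ell/2}$. In state $A$, each $b\in\partial A$ adds $B_b$ at rate one. The chain stops at the first time $\zeta$ when the set is not contained in $\Lambda_{\ell-R-1}$. It thus stays inside $\Lambda_\ell$. Let $w(A)$ be the expected time spent at $A$ before $\zeta$.

Each jump adds at least one site. A jump from $A$ to $A'$ increases $\|G_A\|^2$ by $\|G_{A'}-G_A\|^2$. Hence
$$\sum_Aw(A)|\partial A|\le|\Lambda_\ell|,\qquad\sum_Aw(A)\sum_{b\in\partial A}\|G_{A\cup B_b}-G_A\|^2\le\|F_\ell\|^2.\tag{3.4}$$
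The mean of $\sum_{x\in A_t}e^{|x|}$ grows at most by a factor $e^{Ct}$. This sum starts below $C\ell^de^{\ell/2}$ and is at least $e^{\ell-R}$ at time $\zeta$. Therefore $E\zeta\ge c\ell$, and
$$\mathcal V:=\sum_Aw(A)|A|\ge c\ell^{d+1}.$$

Put $g=\mathcal V^{-1}\sum_Aw(A)G_A$. Writing $b=\{x,x+e_i\}$, shift invariance gives
$$\|\nabla_{0e_i}\Gamma_g-\xi_i\|\le\frac1{\mathcal V}\sum_Aw(A)\sum_x\|\nabla_bG_A-1_{x\in A}\xi_b\|.$$
Fix $r>R+1$. There are three kinds of terms.

- If $b$ misses $A$, the term vanishes.
- If $x+\Lambda_r\subset A$, then (3.3) bounds the term by $\epsilon'_\ell+\epsilon''_r$, where $\epsilon''_r=\|\xi_i-\nu[\xi_i\mid\mathcal F_{\Lambda_r}]\|$.
- At most $C_r|\partial A|$ terms remain. By (3.3) applied to $A\cup B_b$, each is at most $C+C\|G_{A\cup B_b}-G_A\|$. The last norm vanishes unless $b\in\partial A$.

Cauchy–Schwarz and (3.4) now give
$$\|\nabla_{0e_i}\Gamma_g-\xi_i\|\le\epsilon'_\ell+\epsilon''_r+\frac{C_r}\ell+\frac{C\ell^{d/2}\|F_\ell\|}{\ell^{d+1}} .$$
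This tends to zero as $\ell\to\infty$ and then $r\to\infty$.

Finally, $g$ depends on finitely many spins. It can be approximated in $L^2(\nu)$ by local functions depending on the same spins, so $\nabla\Gamma_g\in\mathcal E$. ∎

*Proof of Theorem 3.* Subtract the form $\hat q$ of Lemma 3.1, so that $\max_{x,y\in\Lambda_{4\ell}}\|\xi_{xy}\|=o(\ell)$. Let $F$ be a potential in $\Lambda_{4\ell}$. The functions $\exp(itF/\ell^{1+d/2})$ satisfy the hypothesis of Lemma 3.2, uniformly for bounded $t$. By (3.1),
$$F^\circ:=F-\operatorname{med}(F\mid\mathcal C_\ell)=o(\ell^{1+d/2})\quad\text{in probability.}$$
The median is invariant under exchanges in $\Lambda_\ell$, so $F^\circ$ is a potential there.

Choose $r_\ell=o(\ell^{1+d/2})$ with $\nu(|F^\circ|>r_\ell)\to0$, and let $F_\ell$ be $F^\circ$ truncated at $\pm r_\ell$. For $b\subset\Lambda_\ell$ we have $|\nabla_bF_\ell-\xi_b|\le|\xi_b|$. The left side vanishes outside an event whose probability tends to zero uniformly in $b$. The $\xi_b$ are translates of $d$ fixed functions in $L^2$, so Lemma 3.3 applies. ∎

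## 4. Uniqueness for the limit equation

We need uniqueness when $a$ is a merely measurable matrix and $\Phi$ has flat pieces. The proof combines the chain rule of Alt and Luckhaus [AL], an observation of Carrillo [C], and the kinetic method of Chen and Perthame [CP].

**Lemma 4.1.** *Let $\rho\in C([0,T],\mathcal M)$, $u=\Phi(\rho)\in L^2H^1$ and $j\in L^2$, with $\partial_t\rho+\operatorname{div}j=0$. For $t<0$ set $\rho_t=\rho_0$ and $j=0$. For Lipschitz $w$ put $\mathcal B_w(r)=\int_0^rw(\Phi(k))\,dk$. Then, in distributions on $(0,T)\times\mathbb T^d$,*
$$\partial_t\mathcal B_w(\rho)+\operatorname{div}(w(u)j)=\nabla w(u)\cdot j .$$
*If $w$ is nondecreasing, the inequality $\le$ holds on $(-\infty,T)\times\mathbb T^d$, with right side zero for $t<0$.*

*Proof.* By linearity we may take $w$ nondecreasing. Convexity gives
$$\mathcal B_w(\rho_t)-\mathcal B_w(\rho_{t-h})\le w(u_t)(\rho_t-\rho_{t-h}).$$
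Multiply by $\varphi/h$, where $\varphi\ge0$ is a test function, and integrate. The right side becomes
$$\iint_{t>0}\nabla(\varphi\,w(u_t))\cdot\frac1h\int_{t-h}^tj_s\,ds .$$
Letting $h\to0$ gives the inequality. Forward differences give the reverse inequality on $(0,T)$. ∎

**Proposition 4.2.** *Let $a$ be bounded, Borel, symmetric and nonnegative. Then (1.1) has at most one weak solution with a given initial value.*

*Proof.* Let $\rho$ be a weak solution and put $j=-a(u)\nabla u$. Recall that $\nabla u=0$ almost everywhere on the preimage under $u$ of any null set. For $k\in[0,1]$ define the distribution
$$m(k)=-\partial_t(\rho-k)_+-\operatorname{div}(1_{u>\Phi(k)}\,j).$$

*Step 1: $m(k)\ge0$ on $(-\infty,T)\times\mathbb T^d$.* Let $v=\Phi(k)$ and $\Phi^{-1}(v)=[k_-,k_+]$. In Lemma 4.1, let nondecreasing functions $w$ approximate $1_{(v,1]}$ and $1_{[v,1]}$. This gives $m(k_\pm)\ge0$. Averaging in time,
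$$(\rho_t-k_\pm)_+-(\rho_{t-h}-k_\pm)_+\le-\operatorname{div}\int_{t-h}^t1_{u_s>v}\,j_s\,ds .$$
The right side dominates two bounded functions. It is therefore a measure, and it dominates their maximum. For fixed $r,r'$, the map $k\mapsto(r-k)_+-(r'-k)_+$ is monotone. So the same inequality holds with $k$ in place of $k_\pm$. Divide by $h$ and let $h\to0$.

Integrating $m(k)\ge0$ over $\theta$ and $k$ gives $\|\rho_t\|_{L^2}\le\|\rho_0\|_{L^2}$. With weak continuity, this shows that $\rho_t\to\rho_0$ strongly as $t\to0$.

*Step 2: mollification.* Work in $(0,T)\times\mathbb T^d$. Let $\kappa_\epsilon$ be a nonnegative space-time mollifier, and put
$$\chi(k)=\kappa_\epsilon*1_{\rho>k},\quad m_\epsilon(k)=\kappa_\epsilon*m(k),\quad k_v=\max\Phi^{-1}(v),\quad P(v)=\nabla\chi(k_v).$$
Note that $\{\rho>k_v\}=\{u>v\}$. The Sobolev chain rule gives
$$m_\epsilon(k)=-\int_k^1\partial_t\chi(r)\,dr+\int_{\Phi(k)}^1a(v):\nabla^2\chi(k_v)\,dv,\qquad m_\epsilon(0)=0.\tag{4.1}$$

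Fix $(t,\theta)$, and regard the mollifier centred there as a probability measure. Under it, let $\mathsf n$ be the law of $\rho$. Let $n(v)$ be the density of the absolutely continuous part of the law of $u$. Weighting by $\nabla u$ and pushing forward by $u$ gives the measure $P(v)\,dv$, by the chain rule. Weighting by $\nabla u\cdot a(u)\nabla u$ gives $m_\epsilon(k_v)\,dv$, by the equality in Lemma 4.1.

Apply Cauchy–Schwarz to $a(u)^{1/2}\nabla u$ on the event that $u$ lies in a small interval, and shrink the interval. We get
$$P(v)\cdot a(v)P(v)\le m_\epsilon(k_v)\,n(v)\quad\text{for almost every }v.\tag{4.2}$$

*Step 3: comparison.* Let $\tilde\rho$ be a second solution, and mark the corresponding objects with tildes. Integrate (4.1) against $\tilde{\mathsf n}$. Integrate the same formula for $\tilde m_\epsilon(k)-\tilde m_\epsilon(0)$ against $\mathsf n$. Add the two and integrate by parts in $\theta$. The result is
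$$\frac d{dt}\iint\chi(1-\tilde\chi)\,dk\,d\theta=\int\Big(2\int P\cdot a\tilde P\,dv-\int m_\epsilon\,d\tilde{\mathsf n}-\int\tilde m_\epsilon\,d\mathsf n\Big)d\theta .$$
By (4.2),
$$2P\cdot a\tilde P\le m_\epsilon(k_v)\tilde n(v)+\tilde m_\epsilon(k_v)n(v).$$
Moreover $\int m_\epsilon(k_v)\tilde n(v)\,dv\le\int m_\epsilon\,d\tilde{\mathsf n}$, because $m_\epsilon\ge0$ and $\Phi^{-1}(v)$ is a single point for all but countably many $v$. The symmetric inequality also holds. So the derivative is nonpositive.

Letting $\epsilon\to0$ shows that $\int(\rho_t-\tilde\rho_t)_+\,d\theta$ is essentially nonincreasing. Strong continuity at time zero completes the proof. ∎

## 5. Proof of Theorem 1

Let $H_N$ be the Hamiltonian on the torus, let $\mu_N\propto e^{-H_N}$, and let $m_t=f_t\mu_N$ be the law at time $t$.

### 5.1 Compactness

Fix a smooth $\varphi$ and start the chain from $\mu_N$. By reversibility, each increment of $\int\rho_t^N\varphi$ is half the difference of an increment of its Dynkin martingale and an increment of the corresponding martingale for the reversed path. These martingales have jumps $O(N^{-d-1})$ and predictable quadratic variation $O(N^{-d})$ per unit time.

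By the martingale Bernstein inequality, an oscillation larger than $\epsilon$ on some time interval of length $\delta$ has probability at most $C_\delta\exp(-c\epsilon^2N^d/\delta)$, for large $N$. Every initial law has density at most $e^{CN^d}$ with respect to $\mu_N$. Taking $\delta$ small shows that the laws of $\rho^N$ are tight and that their limits live on continuous paths.

Fix a subsequential limit $Q$, with time marginals $Q_t$. Then $Q_0=\delta_{\rho_0}$.

As in [GPV], we use the entropy production. The microscopic free energy
$$\mathcal H_N(t)=N^{-d}\sum_\eta m_t(\eta)\big(\log m_t(\eta)+H_N(\eta)\big)$$
is uniformly bounded. The inequality $(r-s)(\log r-\log s)\ge2(r-s)^2/(r+s)$ gives
$$-\mathcal H_N'(t)\ge I_N(t):=N^{2-d}\sum_b\mu_N\Big[c_b\frac{(\nabla_bf_t)^2}{f_t(\eta)+f_t(\eta^b)}\Big].\tag{5.1}$$
Hence $\int_0^TI_N\,dt\le C$, and by Cauchy–Schwarz,
$$\int_0^T\operatorname{Av}_b\,\mu_N|\nabla_bf_t|\,dt\le C/N.\tag{5.2}$$

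### 5.2 The local state and its first-order correction

Write $z=(t,\rho,\theta)\in[0,T]\times\mathcal M\times\mathbb T^d$ and $dz=dt\,Q_t(d\rho)\,d\theta$. For a continuous function $G(z,\omega,\eta)$ put $G_x=G(t,\rho^N,x/N,\tau_x\omega^N,\tau_x\eta)$. Define
$$\mathbf M_N[G]=\int_0^T\operatorname{Av}_x\mu_N[G_xf_t]\,dt,\qquad\mathbf D_N^{yy'}[G]=N\int_0^T\operatorname{Av}_x\mu_N[G_x\nabla_{x+y,x+y'}f_t]\,dt .$$
Lemma 2.1 and (5.2) give
$$|\mathbf D_N^{yy'}[G]|\le C|y-y'|^5\|G\|_\infty.\tag{5.3}$$

Pass to a further subsequence along which $\mathbf M_N\to\mathbf M$ and $\mathbf D_N^{0e_i}\to\mathbf D^i$ weakly. Disintegrate $\mathbf M=dz\,\nu_z$. For almost every $z$:

- $\nu_z$ is shift invariant and $\nu_z[\eta_0]=\rho(\theta)$, by construction;
- its $\omega$-marginal is $\mathbb P$, by typicality;
- it is reversible, by (5.2).

Use $r^2/s\ge Gr-G^2s/4$ in (5.1). With (5.2), this gives, for continuous $\vartheta(t)\ge0$ and continuous $G^1,\dots,G^d$,
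$$\sum_i\Big(\mathbf D^i[\vartheta c_iG^i]-\tfrac12\mathbf M[\vartheta c_i(G^i)^2]\Big)\le\liminf_N\int\vartheta I_N\,dt .$$
Thus $\mathbf D^i$ has a density in $L^2(\mathbf M)$. These densities define a form $\xi^z\in L^2(\nu_z)^d$, and
$$\int\vartheta\,\langle\xi^z,\xi^z\rangle\,dz\le\liminf_N\int\vartheta I_N\,dt.\tag{5.4}$$

The form $\xi^z$ is closed for almost every $z$. To see this, fix bonds $b_1,\dots,b_n$, and let $S_k$ be the result of the first $k$ exchanges. Then
$$f\circ S_n-f=\sum_k(\nabla_{b_k}f)\circ S_{k-1}.$$
Translate the bonds by $x$, multiply by $NG_x$, and average as in the definition of $\mathbf D_N$. Change variables in each term by reversibility, first for $\mu_N$ and then, in the limit, for $\nu_z$. The permutations move $\rho^N$ by $o(1)$. The limit is $\mathbf M[G\sum_k\xi^z_{b_k}\circ S_{k-1}]$. It vanishes if $G$ is supported on $\{S_n\eta=\eta\}$, which proves closedness. The same argument gives
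$$\mathbf D_N^{yy'}[G]\to\mathbf M[G\,\xi^z_{yy'}].\tag{5.5}$$

Call $\Psi(z)$ *smooth* if it is a smooth function of $t$, of $\theta$ and of finitely many Fourier coefficients of $\rho$, with compact support in $t\in(0,T)$. Truncate (2.3) at $n\le\sqrt N$ and use the exchange symmetry of $\gamma_n\mu_N$. This gives
$$N\,\mathbf M_N[G(\tau_vY-Y)]=\frac12\sum_{1\le n\le\sqrt N}\mathbf D_N^{0,nv}[G\gamma_n(\eta_0-\eta_{nv})]+o(1).\tag{5.6}$$
Formula (5.6) holds uniformly over functions $G(\omega,\eta)$ with $|G|\le1$ that do not depend on the exchanged spins. It also holds for smooth $G=\Psi(z)$, since the $n$th exchange changes $\Psi$ by $O(nN^{-d-1})$. By (5.3), the right side of (5.6) is bounded.

### 5.3 Local equilibrium

**Lemma 5.1.** *For almost every $z$ we have $\nu_z\in\mathscr G(u(z))$, where $u(z)=\Phi(\rho(\theta))$.*

*Proof.* We first recover Georgii's description [G] of $\nu_z$ as a mixture of Gibbs measures. Let a bar denote the upper limit of averages over the boxes $\Lambda_r$, and put $U=\overline{\alpha\eta}/\bar\alpha$. This function is shift invariant and insensitive to changes of finitely many spins.

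Let $g$ be local and not depend on $\eta_0$. For distant $y$, (2.1) gives $\nu_z[g\alpha_0\alpha_y(\eta_0-\eta_y)]=0$. Averaging over $y$ gives
$$\nu_z[g\,\bar\alpha\,\alpha_0(\eta_0-U)]=0.$$
This extends to bounded measurable $g$ not depending on $\eta_0$, so the factor $\bar\alpha$ can be dropped. By (2.2), $\nu_z$ is Gibbs with parameter $U$, conditionally on $U$.

When $0<U<1$, the exponential Chebyshev inequality shows that $\bar\eta$ is a subgradient of $p$ at $\log(U/(1-U))$. Thus $U=\Phi(\bar\eta)$ almost surely, and this is also true when $U\in\{0,1\}$. It follows that
$$g_k:=\Phi(n_{\Lambda_k}/|\Lambda_k|)\to U\quad\text{in }L^2(\mathbf M).$$
Let $\delta_k=\|g_k-U\|_{L^2(\mathbf M)}$. By (2.4), the spatial averages of $Y$ also converge to $U$ in $L^2(\mathbf M)$.

We next prove a two-block estimate: for small $\epsilon>0$,
$$\limsup_N\sup_{|y|\le\epsilon N}\mathbf M_N[(g_k-\tau_yg_k)^2]\le C(\delta_k^2+\epsilon).\tag{5.7}$$
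Fix $i$. Let $g$ be a translate of $g_k$ supported in $\{x_i<0\}$. Let $Y'$ be the average of $\tau_yY$ over a cube $[0,r)^d$, with $r$ so large that $\mathbf M[(Y'-U)^2]\le\epsilon$. For $0\le n\le\epsilon N$, telescope $\tau_{nv}Y'-Y'$ and apply (5.6) to each term. None of the exchanges meets the support of $g$. Hence $|\mathbf M_N[g(\tau_{nv}Y'-Y')]|\le C\epsilon$, and shift invariance gives
$$\mathbf M_N[(g-\tau_{nv}Y')^2]\le\mathbf M_N[(g-Y')^2]+C\epsilon .$$
The triangle inequality gives (5.7) for $y=\pm nv$. A general $y$ is a sum of $d$ such vectors and a bounded remainder. Every fixed translate of $g_k$ is within $\delta_k$ of $U$, so (5.7) follows.

For each $\delta>0$ there is $C_\delta$ such that
$$|\Phi(EZ)-r|\le\delta+C_\delta E|\Phi(Z)-r|$$
for all $r\in[0,1]$ and all $[0,1]$-valued variables $Z$. This follows by compactness, because the level sets of $\Phi$ are intervals. Let $\kappa_\epsilon$ be a spatial mollifier supported in $|\theta|\le\epsilon$. Up to $o(1)$, $\kappa_\epsilon*\rho^N$ is a convex combination of the block densities appearing in (5.7). Therefore
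$$\mathbf M\big|\Phi(\kappa_\epsilon*\rho(\theta))-g_k\big|\le T\delta+C_\delta(\delta_k+\sqrt\epsilon).$$
Let $k\to\infty$, then $\epsilon\to0$, then $\delta\to0$. We obtain $U=\Phi(\rho(\theta))$, $\mathbf M$-almost everywhere. ∎

### 5.4 The current

Take $G=\Psi$ smooth in (5.6). By summation by parts and Lemma 5.1, the left side tends to $-(R+1)\int u\,\partial_{\theta_i}\Psi\,dz$. By (5.3) and (5.5), the right side tends to $(R+1)\int\Psi\operatorname{sl}_i(\xi^z)\,dz$. Hence
$$\nabla u=\operatorname{sl}(\xi^z),\qquad\int|\nabla u|^2dz<\infty.\tag{5.8}$$

For any observable $O_t(\eta)$ that is smooth and compactly supported in time, the forward equation gives
$$\int\mu_N[f_t\,\partial_tO_t]\,dt=\frac{N^2}2\int\sum_b\mu_N[c_b\nabla_bO_t\,\nabla_bf_t]\,dt.\tag{5.9}$$

First take $O_t=N^{-1}\operatorname{Av}_x\Psi(t,\rho^N,x/N)\,\tau_xg$, with $g$ local. The left side of (5.9) tends to zero. For $b=\{x,x+e_i\}$,
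$$\nabla_bO_t=N^{-d-1}\big(\Psi(t,\rho^N,x/N)\nabla_b\Gamma_g+O(1/N)\big).$$
So $\int\Psi\langle\xi^z,\nabla\Gamma_g\rangle\,dz=0$. Using a countable dense family of functions $g$ for each finite support, we conclude that
$$\xi^z\perp\mathcal E\quad\text{for almost every }z.\tag{5.10}$$

Next take $O_t=\Psi(t,\rho^N)$. Now
$$\nabla_bO_t=N^{-d-1}\Big((\eta_x-\eta_{x+e_i})\,\partial_i\frac{\delta\Psi}{\delta\rho}(x/N)+O(1/N)\Big).$$
Define $j\in L^2(dz)$ by $q\cdot j(z)=-\langle\hat q,\xi^z\rangle$ for all $q\in\mathbb R^d$. Then (5.9) becomes
$$\int\Big(\partial_t\Psi+j\cdot\nabla\frac{\delta\Psi}{\delta\rho}\Big)dz=0.\tag{5.11}$$

Suppose that $u=u(z)\in\mathcal U$. Then $\nu_z=\nu_u$. By Theorem 3 and (5.10), $\xi^z$ is the orthogonal projection of some $\hat q$ onto $\mathcal E^\perp$. By the definition of $\sigma$, this gives $j=-\sigma(u)q$ and $\langle\xi^z,\xi^z\rangle=q\cdot\sigma(u)q$. By Lemma 2.2 and (5.8), $\nabla u=u(1-u)q$. Thus
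$$j=-a(u)\nabla u,\qquad\langle\xi^z,\xi^z\rangle=-\frac{j\cdot\nabla u}{u(1-u)}\qquad\text{on }\{u\in\mathcal U\}.\tag{5.12}$$

The set $\{u\notin\mathcal U\}$ may have positive measure, since it contains the coexistence region. On it $\nabla u=0$ almost everywhere. We must show that $j$ vanishes there too.

### 5.5 Convergence of the free energy

A result of the following kind was proved for other models by Kosygina [K].

**Lemma 5.2.** *For continuous $\vartheta$,*
$$\int\vartheta\,\mathcal H_N\,dt\to\int\vartheta(t)\,\psi(\rho(\theta))\,dz.$$

*Proof.* Let $\Lambda=\Lambda_k$. Let $Z^{\rm can}_\Lambda(\omega,\eta)$ be the sum of $e^{-H_\Lambda}$ over the configurations that agree with $\eta$ outside $\Lambda$ and have the same $n_\Lambda$. The functions $\psi_k=-|\Lambda|^{-1}\log Z_\Lambda^{\rm can}$ are local and uniformly bounded.

Write $\mathsf S$ for Shannon entropy under $m_t$. Conditioning on $n_\Lambda$ and using the Gibbs variational inequality gives
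$$\mathsf S(\eta_\Lambda)\le m_t[H_\Lambda+\log Z^{\rm can}_\Lambda]+Ck^{d-1}+\log(|\Lambda|+1).$$
In the other direction, with $\bar f=\mu_N[f_t\mid\eta_{\Lambda^c},n_\Lambda]$,
$$\mathsf S(\eta_\Lambda\mid\eta_{\Lambda^c})\ge\mathsf S(\eta_\Lambda\mid\eta_{\Lambda^c},n_\Lambda)=m_t[H_\Lambda+\log Z^{\rm can}_\Lambda]-\mu_N[f_t\log(f_t/\bar f)].$$
The conditional state spaces are connected by exchanges, and their weights are bounded below in terms of $k$. So the last expectation is at most
$$C_k\,\mu_N|f_t-\bar f|\le C_k\sum_{b\subset\Lambda}\mu_N|\nabla_bf_t|.$$

Pack the torus with disjoint translates of $\Lambda$. The total entropy is at least the sum of their conditional entropies. It is at most the sum of their marginal entropies plus $O(kN^{d-1})$. The block energies add up to $H_N+O(N^d/k+kN^{d-1})$. Average over translations of the packing and use (5.2). This gives
$$\limsup_N\Big|\int\vartheta\,\mathcal H_N\,dt-\mathbf M[\vartheta\psi_k]\Big|\le C\,\frac{\log k}k\qquad(k\ge2).$$

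If $0<u(z)<1$, the conditional law of $n_\Lambda$ given $\mathcal F_{\Lambda^c}$ under $\nu_z$ is $Z_\Lambda^{\rm can}e^{\lambda n_\Lambda}/Z_\Lambda(\lambda)$, with $\lambda=\psi'(\rho(\theta))$. Its entropy lies between $0$ and $\log(|\Lambda|+1)$. Hence
$$\nu_z[\psi_k]\to\lambda\rho(\theta)-p(\lambda)=\psi(\rho(\theta)).$$
If $u(z)$ is $0$ or $1$, the limit is the energy per site of the empty or full configuration. This equals $\psi(0)$ or $\psi(1)$, as one sees by letting $\lambda\to\mp\infty$. Bounded convergence finishes the proof. ∎

### 5.6 Conclusion

We use the superposition principle of Ambrosio and Trevisan [AT, Theorem 7.1]. It concerns a weakly continuous curve of probability measures on $\mathbb R^\infty$ that solves the continuity equation against smooth cylinder functions, for a Borel vector field each of whose coordinates is integrable along the curve. It states that such a curve is the family of time marginals of a probability measure on coordinatewise absolutely continuous integral curves of the field.

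Embed $\mathcal M$ as a compact subset of $\mathbb R^\infty$ by real Fourier coefficients, and apply this to (5.11). We obtain a law $\tilde Q$ on $C([0,T],\mathcal M)$, with marginals $Q_t$, under which
$$\partial_t\rho+\operatorname{div}j(t,\rho_t,\cdot)=0.$$
Along almost every path, $j\in L^2$, and $u\in L^2H^1$ by (5.8).

Let $\vartheta\ge0$ be smooth with compact support in $(0,T)$. Apply Lemma 4.1 with $w(u)$ equal to $\log(u/(1-u))$ truncated at $\pm K$. Test against $\vartheta$ and average over $\tilde Q$. As $K\to\infty$, $\mathcal B_w\to\psi-\psi(0)$ uniformly. Since $\nabla u=0$ on $\{u\notin\mathcal U\}$, formula (5.12) and monotone convergence give
$$\int\vartheta'(t)\,\psi(\rho(\theta))\,dz=\int_{\{u\in\mathcal U\}}\vartheta\,\langle\xi^z,\xi^z\rangle\,dz .$$
On the other hand, Lemma 5.2, (5.1) and (5.4) give
$$\int\vartheta'(t)\,\psi(\rho(\theta))\,dz=\lim_N\int\vartheta'\,\mathcal H_N\,dt\ge\int\vartheta\,\langle\xi^z,\xi^z\rangle\,dz .$$
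Therefore $\xi^z=0$, and so $j=0$, almost everywhere on $\{u\notin\mathcal U\}$.

Thus $j=-a(u)\nabla u$ almost everywhere, and $\tilde Q$ is concentrated on weak solutions with initial value $\rho_0$. Every $\rho_0$ is the limit of some sequence of initial laws, so this also proves existence. By Lemma 2.2 and Proposition 4.2, the weak solution $\rho$ is unique. Hence $Q_t=\delta_{\rho_t}$ for all $t$, and $Q=\delta_\rho$. Convergence in law to a deterministic continuous path is uniform convergence in probability. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Consider Ising measures
$$\mu(s)\propto\exp\Big(\sum J_{xy}s_xs_y+\sum h_xs_x\Big)$$
on finite sets $D\subset\mathbb Z^d$, with $0\le J_{xy}\le J_*$ and range at most $R$. The chemical potential adds $\lambda/2$ to each field. For a family $\mathscr C$ of such measures, let $\Theta(r)$ be the supremum, over $\mu\in\mathscr C$ and $x\in D$, of
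$$\mu\big(s_x=1\mid s\equiv1\text{ on }D\setminus(x+\Lambda_r)\big)-\mu\big(s_x=1\mid s\equiv-1\text{ on }D\setminus(x+\Lambda_r)\big).$$

### 6.1 Boundary influence and the Poincaré inequality

The next lemma is the argument of Martinelli and Olivieri [MO]. We include it because our systems are inhomogeneous.

**Lemma 6.1.** *If $\Theta(r)\le Ce^{-cr}$, then there is $C'$ such that $\operatorname{Var}_\mu g\le C'\sum_x\mu[(\nabla_xg)^2]$ for all $\mu\in\mathscr C$ and all $g$.*

*Proof.* Run the heat-bath spin-flip dynamics from all initial states under the monotone coupling. Let $\phi(t)$ be the supremum, over $\mu$ and $x$, of the probability that the chains started from all plus and all minus differ at $x$ at time $t$.

Each update has probability at least $c$ of giving a result that does not depend on the neighbouring spins. So the chains in $x+\Lambda_r$ with frozen plus or minus exterior equilibrate at a rate bounded below in terms of $r$. Comparison with them gives $\limsup_t\phi(t)\le\Theta(r)$ for every $r$. Hence $\phi(t)\to0$.

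We claim that
$$\phi(2t)\le|\Lambda_r|\phi(t)^2+\Theta(r).\tag{6.1}$$
With probability at most $|\Lambda_r|\phi(t)$, the extreme chains differ somewhere in $x+\Lambda_r$ at time $t$. Given this, they differ at $x$ at time $2t$ with probability at most $\phi(t)$.

Otherwise both agree in that box with the stationary chain. From then on they lie between the two chains in the box that start from this stationary configuration and have frozen plus and minus exteriors. The common initial law of these two chains lies stochastically between their equilibria. So they differ at $x$ with probability at most $\Theta(r)$. This proves (6.1).

Take $r$ to be a large multiple of $\log(1/\phi(t))$. Then $\phi(2t)\le\phi(t)^{3/2}$ for large $t$. Since $\phi$ is nonincreasing, it decays faster than any power.

Two chains that initially differ only at $y$ differ at $x$ at time $t$ with probability at most $\min(\phi(t),e^{Ct-|x-y|})$, by monotonicity and finite speed of propagation. For a fixed large $t_1$, the sum of these bounds over $x$ is at most $\frac12$. The semigroup at time $t_1$ therefore contracts the Hamming Lipschitz seminorm by a factor $\frac12$. Applying this to an eigenfunction shows that the spectral gap is at least $(\log2)/t_1$. ∎

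*Proof of Theorem 2(b).* Let $\mathscr C$ consist of all nearest-neighbour systems with $J\le\beta$ and arbitrary fields. By the inequality of Ding, Song and Sun [DSS, Theorem 1.1], the boundary influence is largest at zero field. By Griffiths' inequality it is then at most the influence in the homogeneous model at $\beta$. For $\beta<\beta_c$ the latter decays exponentially [ABF]; see also [DSS, Section 1].

Thus $\Theta(r)\le Ce^{-cr}$, and the Gibbs measure is unique for every $\omega$ and $\lambda$. Boundary conditions only change the fields, so Lemma 6.1 gives (P) with $\varepsilon_\ell=0$. ∎

### 6.2 Positive fields at arbitrary temperature

Fix $h>0$, and let $\mathscr C_h$ be the family of all systems with $h_x\ge h$ for every $x$. For the homogeneous model, exponential decay of the boundary influence is proved in [O]. We need a version uniform over $\mathscr C_h$. The first step is the Lee–Yang argument of Penrose and Lebowitz [PL].

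**Lemma 6.2.** *If $\mu,\mu'\in\mathscr C_h$ have the same sites, couplings and fields within distance $r$ of $x$, then $|\mu[s_x]-\mu'[s_x]|\le Ce^{-cr}$.*

*Proof.* Give a minus spin at $y$ an extra complex weight $\zeta_y$. By the Lee–Yang theorem [LY], the partition function does not vanish when all $|\zeta_y|<e^{2h}$. Let $P(\zeta)$ be the normalized weight of $\{s_x=-1\}$ when all $\zeta_y=\zeta$.

If $|\zeta|\le e^h$, we may multiply $\zeta_x$ by any $w$ with $|w|<e^h$. So $1-P+Pw\ne0$ for all such $w$, which implies $|P(\zeta)|\le(e^h-1)^{-1}$.

In the Taylor expansion of the logarithm of the partition function, only monomials whose support is connected in the interaction graph appear. Hence the Taylor coefficients of $P$ up to order $\lfloor r/R\rfloor-1$ are the same for $\mu$ and $\mu'$. Apply the Schwarz lemma to the difference on $|\zeta|\le e^h$, and evaluate at $\zeta=1$. ∎

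The second step screens off negative boundary spins. Let $\mu\in\mathscr C_h$ and $A=D\cap\Lambda_r$, and condition on arbitrary spins in $D\setminus A$. As in the Edwards–Sokal coupling [ES], take each pair $\{x,y\}$ that meets $A$ and has $s_x=s_y$, and open it with probability $1-e^{-2J_{xy}}$. Let $\mathcal K$ be the set of sites of $A$ joined by an open path to a minus site of $D\setminus A$.

The weight of a closed pair does not depend on the spins. So, given $\mathcal K$, the spins in $A\setminus\mathcal K$ form a system in $\mathscr C_h$. Its couplings are unchanged, and its fields change only through the plus sites of $D\setminus A$.

**Lemma 6.3.** *Uniformly in $\mu$ and in the boundary spins, $P(\mathcal K\cap\Lambda_{2r/3}\ne\emptyset)\le Ce^{-cr}$.*

*Proof.* We cut $\mathcal K$ along a thin section, in the spirit of [BIV]. Let $r$ be large, and suppose that $\mathcal K$ meets $\Lambda_{2r/3}$. There is $t\in[3r/4,r-R]$ with
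$$|\mathcal K\cap\Lambda_{t+R}|\le(1+r^{-1/2})|\mathcal K\cap\Lambda_t|,$$
since otherwise $|\mathcal K|\ge e^{c\sqrt r}>|\Lambda_r|$.

Put $\mathcal K'=\mathcal K\cap\Lambda_t$ and $k=|\mathcal K'|$. An open path crosses from $\Lambda_{2r/3}$ to the outside of $\Lambda_t$, so $k\ge cr$. Let $E$ be the set of open pairs leaving $\mathcal K'$, oriented outward. Then $|E|\le Ckr^{-1/2}$. All spins in $\mathcal K'$ are minus. Once $E$ is closed, $\mathcal K'$ is exactly the union of the open clusters of the initial points of $E$.

Fix $E$ and $k$. The map that closes $E$ and flips $\mathcal K'$ is therefore injective. It multiplies the joint weight of spins and pairs by at least $e^{2hk-2J_*|E|}$. For each $k$ there are at most $\exp(Ckr^{-1/2}\log r)$ choices of $E$. For large $r$ the probability is thus at most $\sum_{k\ge cr}e^{-hk}$. ∎

*Proof of Theorem 2(a).* Take $\mathcal U=(0,1)\setminus\{\frac12\}$. By spin-flip symmetry we may assume $\lambda>0$. Put $h=\lambda/2$.

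With plus boundary spins, the system in $D\cap(x+\Lambda_r)$ belongs to $\mathscr C_h$. With minus boundary spins, it is a mixture over $\mathcal K$ of systems in $\mathscr C_h$. By Lemma 6.3, outside an event of probability $Ce^{-cr}$, these systems agree with the plus system within distance $r/2$ of $x$. Lemma 6.2 then gives $\Theta(r)\le Ce^{-cr}$ for $\mathscr C_h$. Hence the Gibbs measure is unique for every $\omega$, and Lemma 6.1 applies to $\mathscr C_h$.

To prove (P), sample $(\omega,\eta)$ from $\nu_u$ and construct $\mathcal K$ in $\Lambda_{2\ell}$. On the event $\{\mathcal K\cap\Lambda_{\ell+R}=\emptyset\}$, conditioning on $\mathcal K$ does not change the law of $\eta_{\Lambda_\ell}$ given $\mathcal F_{\Lambda_\ell^c}$. Therefore
$$\begin{aligned}\nu_u\big[\operatorname{Var}(g\mid\mathcal F_{\Lambda_\ell^c})\big]&\le E\operatorname{Var}(g\mid\mathcal K,\mathcal F_{\Lambda_\ell^c})+Ce^{-c\ell}\|g\|_\infty^2\\&\le E\operatorname{Var}(g\mid\mathcal K,\mathcal F_{\Lambda_{2\ell}^c})+Ce^{-c\ell}\|g\|_\infty^2\\&\le C\sum_{x\in\Lambda_{2\ell}}\nu_u[(\nabla_xg)^2]+Ce^{-c\ell}\|g\|_\infty^2 .\end{aligned}$$
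The last step is Lemma 6.1 for the conditional system on $\Lambda_{2\ell}\setminus\mathcal K$. This proves (H). ∎
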